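# Quantifier Alternation for Traces and Regular Signatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quantifier alternation hierarchy of first-order logic over Mazurkiewicz traces. A trace may be presented by its dependence graph or by its causal order, and the two resulting hierarchies differ. For both, decidability was known at most for the lowest levels, whereas a solution at all levels has recently been announced for words.

We prove that separation and membership are decidable for every level $\Sigma_n$ of both hierarchies. We obtain the same result for words equipped with any finite signature of regular predicates that includes the order.

## 1. Introduction

A regular property can be written in many ways, and one would like to find the simplest logical sentence that expresses it. For a fixed fragment of logic, this leads to the *membership* problem: decide whether a given regular language is definable in the fragment. For first-order logic (FO) over words, it was solved by Schützenberger, McNaughton and Papert [19, 12]. The next question is how many blocks of quantifiers a language needs, that is, to which levels $\Sigma_n$ it belongs. By the results of Thomas [21] and of Perrin and Pin [14], these are the half levels of the dot-depth or Straubing–Thérien hierarchy, depending on the signature.

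Over words, progress came one level at a time. Membership for $\Sigma_2$ is due to Arfi [2] and to Pin and Weil [15]. Place and Zeitoun [17] reached $\Sigma_3$ by solving a harder problem, *separation*, for $\Sigma_2$. Place [16] then solved separation for $\Sigma_3$, and membership for dot-depth three is obtained in [18]. Finally, a recent preprint [9] announces that every level of the dot-depth hierarchy is decidable.

Much less is known for Mazurkiewicz traces, the standard model of concurrent executions [7]. FO-definability is decidable [10, 8], and it does not matter whether formulas refer to the dependence graph or to the causal order. For fragments, it does matter. Diekert, Horsch and Kufleitner [6] studied both alternation hierarchies and showed that the causal order is more expressive. Their effective characterizations, and those of Kufleitner [11], concern the second level over dependence graphs. To our knowledge, no level $\Sigma_n$ with $n\ge3$ was known to be decidable in either hierarchy.

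We settle all levels $\Sigma_n$ of both. There are two obstacles to using results on words. First, formulas on traces cannot see the order in which concurrent events are written. Second, the causal order is not compositional: the relation between two events is not determined by their relations to an event written between them. To overcome the second obstacle, we solve the problem for *every* finite signature of regular predicates containing the order. In general, the resulting classes are not levels of any concatenation hierarchy. Our proof does not use [9], and we claim no novelty for the classical word signatures treated there.

Several ingredients have a history. Our loop lemma is a form of the inequality by which Pin and Weil describe polynomial closure [15], exploited for separation in [17, 16]. Our automata are the S-automata of Bojańczyk and Colcombet [3], modified to count factors that pass a test. They are compared as cost functions are [4]. The induction on $\mathcal J$-classes is in the style of factorization forests [20], and the termination argument resembles the one for Coquand's debates [5]. The use of normal forms for traces comes from Ochmański [13] and from Ebinger and Muscholl [8].

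Section 2 states the problems and the main theorem, and ends with a plan of the proof.

## 2. Presentation of the Problem

### 2.1. Quantifier Alternation over Words and Traces

**Signatures.** Let $A$ be a finite alphabet. A *predicate* of arity $d\geq0$ associates to every word of $A^*$ a $d$-ary relation on its positions. It is *regular* if it is definable in monadic second-order logic (MSO). An *ordered regular signature* is a finite set $\sigma$ of regular predicates containing the order $<$ and the letter predicates.

Both $\Sigma_0$ and $\Pi_0$ consist of the quantifier-free formulas. The class $\Sigma_{n+1}$ is the closure of $\Pi_n$ under $\wedge$, $\vee$ and $\exists$. The class $\Pi_{n+1}$ consists of the negations of its formulas, and $\mathcal B\Sigma_n$ is the Boolean closure of $\Sigma_n$. We write the signature in brackets, omitting the letter predicates.

The classes $\Sigma_n[\sigma]$ need not be closed under quotients. For example, let $\sigma$ consist of the order, the letters, and the predicate "$x$ carries $a$, $y$ carries $b$, and their distance is even". No sentence distinguishes $c^m$ from $c^{m+1}$ for all $m$, but a $\Sigma_1$ sentence distinguishes $ac^mb$ from $ac^{m+1}b$ for all $m$.

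**Traces.** Let $D$ be a reflexive and symmetric *dependence* relation on $A$. Two words are *equivalent* if one is obtained from the other by repeatedly exchanging adjacent independent letters. A *trace* is an equivalence class. We identify recognizable trace languages with regular languages closed under equivalence.

For positions $x,y$ of a word, write $x\mathrel{E}y$ if $x<y$ and their letters are dependent. This is the *dependence graph*. Its transitive closure $\prec$ is the *causal order*. Up to isomorphism, both labeled structures depend only on the trace. This gives two hierarchies of trace languages, $\Sigma_n[E]$ and $\Sigma_n[\prec]$, neither of which has access to $<$.

### 2.2. Decision Problems

A language $L_1$ is *$\mathcal F$-separable* from $L_2$ if some sentence of the fragment $\mathcal F$ holds on all of $L_1$ and nowhere on $L_2$. The *separation problem* asks this for two given regular languages, or two recognizable trace languages. Membership is the case where $L_2$ is the complement of $L_1$.

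**Theorem 2.1.** *The following hold for all $n\geq1$. The level, the alphabet, the signature and the dependence relation may be part of the input.*

*a) Separation is decidable for $\Sigma_n[\sigma]$, for every ordered regular signature $\sigma$.*

*b) Separation of recognizable trace languages is decidable for $\Sigma_n[\prec]$.*

*c) Two recognizable trace languages are $\Sigma_n[E]$-separable if and only if they are $\Sigma_n[<]$-separable as word languages. In particular, this is decidable. For $n\geq 2$, the same equivalence holds for $\mathcal B\Sigma_n$.*

Complementing and testing the levels in turn gives the following consequence.

**Corollary 2.2.** *In each of these settings, membership is decidable for $\Sigma_n$, $\Pi_n$ and $\Sigma_n\cap\Pi_n$. Given an FO sentence, one can compute the least $n\ge1$ such that it is equivalent to a $\Sigma_n$ sentence.*

Section 3 collects standard tools. Section 4 introduces our two main objects, comparisons and automata with tests. Section 5 gives a generic algorithm for them. We apply it to regular signatures in Section 6 and to traces in Section 7.

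## 3. Preliminaries

**Semigroups.** We use two classical facts about a finite semigroup $S$. The first follows from Ramsey's theorem and the second from Green's theory.

**Fact 3.1.** *For every $m$ there is $r$ such that every sequence of $r$ elements of $S$ contains $m$ consecutive nonempty factors with the same idempotent product.*

**Fact 3.2.** *If $fg\mathrel{\mathcal J}f$ then $f\in fgS^1$, and if $fg\mathrel{\mathcal J}g$ then $g\in S^1fg$. If $e$ is idempotent, $f=efe$ and $f\mathrel{\mathcal J}e$, then some positive power of $f$ equals $e$.*

**Games.** The *$(n,k)$-game* on $(u,v)$ has $n$ rounds. In the first, Spoiler pebbles at most $k$ positions of $u$ and Duplicator answers in $v$. The words exchange roles after each round. Duplicator wins if the pebbles form a partial isomorphism for the signature under consideration. We then write $u\preccurlyeq_{n,k}v$. The following is the usual Ehrenfeucht–Fraïssé theorem.

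**Fact 3.3.** *Every $\Sigma_n$ sentence is preserved by $\preccurlyeq_{n,k}$ for $k$ large enough. Moreover, $L_1$ is not $\Sigma_n$-separable from $L_2$ if and only if for every $k$ there are $u\in L_1$ and $v\in L_2$ with $u\preccurlyeq_{n,k}v$.*

**Graded languages.** A *graded language* is a decreasing sequence $L=(L_k)_{k\geq1}$ of languages. We view a language as a constant sequence, and take unions and intersections componentwise. We say that $L$ is *persistent* if no $L_k$ is empty. Two graded languages are *equivalent* if every term of each contains some term of the other.

Equivalence is compatible with unions and intersections, and it preserves persistence. A finite union is persistent if and only if one of its members is.

## 4. Comparisons and Automata with Tests

### 4.1. Comparisons

Since our predicates are not compositional, a comparison between two factors must record information for later use by their context. We store it in a finite monoid.

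A *base* consists of:

- a finite monoid $N$ with a compatible partial order $\leq$;
- an order-preserving involutive automorphism $\nu\mapsto\bar\nu$ of $N$;
- for each letter $a$, an element $[a]\in N$ fixed by this automorphism;
- relations $\sqsubseteq^\nu_{0,k}$ on $A^*$, for $\nu\in N$ and $k\geq1$.

We require the following properties for $n=0$.

- **(P1)** If $u\sqsubseteq^\nu_{n,k}v$, this remains true when $\nu$ increases or $k$ decreases.
- **(P2)** We have $\varepsilon\sqsubseteq^1_{n,k}\varepsilon$ and $a\sqsubseteq^{[a]}_{n,k}a$. If $u\sqsubseteq^\nu_{n,k}v$ and $u'\sqsubseteq^{\nu'}_{n,k}v'$, then $uu'\sqsubseteq^{\nu\nu'}_{n,k}vv'$.
- **(P3)** For each $k$ there is a congruence $\sim_{n,k}$ of finite index such that whether $u\sqsubseteq^\nu_{n,k}v$ holds depends only on $\nu$ and on the classes of $u$ and $v$.

A *marking* of $u$ with $r\geq0$ marks is a factorization $u=u_0a_1u_1\cdots a_ru_r$ in which the $a_i$ are letters. Define $u\sqsubseteq^\nu_{n+1,k}v$ to hold if every marking of $u$ with at most $k$ marks has an *answer*. This is a marking $v=v_0a_1v_1\cdots a_rv_r$, together with $\nu_0,\dots,\nu_r\in N$, such that
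$$v_i\sqsubseteq^{\bar\nu_i}_{n,k}u_i\ \text{ for all }i,\qquad\text{and}\qquad \nu_0[a_1]\nu_1\cdots[a_r]\nu_r\leq\nu .$$

**Lemma 4.1.** *Properties (P1)–(P3) hold for all $n$. For $n\geq1$, we also have:*

1. *(Flip) If $u\sqsubseteq^\nu_{n,k}v$, then $v\sqsubseteq^{\bar\nu}_{n-1,k}u$.*
2. *(Cut) For every $k$ there is $k'$ such that $uu'\sqsubseteq^\nu_{n,k'}v$ implies $v=v_1v_2$ with $u\sqsubseteq^{\nu_1}_{n,k}v_1$, $u'\sqsubseteq^{\nu_2}_{n,k}v_2$ and $\nu_1\nu_2\leq\nu$.*
3. *(Loop) If $y\sim_{n,k}yy$, $y\sqsubseteq^{\nu}_{n,k}v$, $y\sqsubseteq^{\nu'}_{n,k}v'$ and $w\sqsubseteq^{\bar\rho}_{n-1,k}y$, then $y\sqsubseteq^{\nu\rho\nu'}_{n,k}vwv'$.*

*Proof.* Properties (P1) and (P2) follow by induction on $n$. For products, split a marking of $uu'$ in two and concatenate the answers. For (P3), the *type* of a marking is its sequence of marked letters and of $\sim_{n-1,k}$-classes of factors. Let $u\sim_{n,k}u'$ if the markings of $u$ and $u'$ with at most $k$ marks have the same types. This congruence is as required.

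Flip is the case of no marks. For Cut, we may assume $u'\neq\varepsilon$. For each type with at most $k$ marks realized in $u$, choose a marking of that type, and do the same in $u'$. Mark in $uu'$ all the positions used, and also the first letter of $u'$. The number of marks is bounded by some $k'\geq k$ depending only on $n$ and $k$.

Take an answer in $v$, and cut $v$ just before the mark that matches the first letter of $u'$. Let $\nu_1$ and $\nu_2$ be the products in $N$ on the two sides. By (P2), erasing corresponding marks turns an answer into an answer with the same product. Hence every chosen marking has an answer. By (P3), so does every marking of the same type.

For Loop, (P3) allows us to prove the conclusion for $y^{k+3}$ instead of $y$. Any $k$ marks leave an inner copy of $y$ unmarked, so write $y^{k+3}=y^i\,y\,y^j$ accordingly, with $i,j\geq1$. As $y^i\sim_{n,k}y\sim_{n,k}y^j$, we can answer the marks of $y^i$ in $v$ and those of $y^j$ in $v'$. Match the unmarked copy with $w$, and apply (P2) at level $n-1$. ∎

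For a graded language $L$, define
$$({\downarrow}^\nu_nL)_k=\{u\mid\exists v\in L_k,\ u\sqsubseteq^\nu_{n,k}v\},\qquad({\uparrow}^\nu_nL)_k=\{v\mid\exists u\in L_k,\ u\sqsubseteq^\nu_{n,k}v\}.$$
The next fact is immediate.

**Fact 4.2.** *$L\cap{\uparrow}^\nu_nT$ is persistent if and only if $T\cap{\downarrow}^\nu_nL$ is persistent.*

### 4.2. Automata with Tests

An *automaton with tests* $\mathcal A$ is a finite directed graph whose edges are labeled by letters, together with a finite set of *counters*. Each counter $i$ comes with:

- a set of edges called *$i$-resets*, some of which are *$i$-checks*;
- a set $V_i$ of vertices;
- a graded language $X^i$, its *test*.

Deleting the $i$-resets from a path splits it into *$i$-segments*, which may be empty. An *$(i,k)$-witness* is a nonempty path without $i$-resets that has both ends in $V_i$ and whose label lies in $X^i_k$. An $i$-segment is *$k$-rich* if it contains $k$ non-overlapping $(i,k)$-witnesses.

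A *configuration* is a vertex together with a set of counters, which it is said to *credit*. Consider a path from the vertex of a configuration $p$ to that of a configuration $q$. An $i$-segment is *paid* if it is $k$-rich, or if it is the first one and $p$ credits $i$. The path is a *$k$-run from $p$ to $q$* if, for every $i$:

- every $i$-segment followed by an $i$-check is paid;
- if $q$ credits $i$, the last $i$-segment is paid.

The labels of these runs form a graded language $L^{pq}(\mathcal A)$. If initial and final vertices are given, $\mathcal A$ *recognizes* any graded language equivalent to the union of the $L^{pq}(\mathcal A)$ for $p$ initial and $q$ final, both without credit.

The product of two automata, with the disjoint union of their counters, computes the intersections of their languages $L^{pq}$. We write $\mathcal A-i$ for $\mathcal A$ without the counter $i$ and without the $i$-resets.

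**Lemma 4.3.** *A $k$-run from $p$ to $q$ followed by a $k$-run from $q$ to $q'$ is a $k$-run from $p$ to $q'$.*

*Conversely, cut an $(r+1)k$-run from $p$ to $q$ into consecutive pieces, so that no segment of any counter has more than $r$ cutting points in its interior. Then one can put configurations at the cutting points so that every piece is a $k$-run.*

*Proof.* The first statement follows from the definition. For the second, go from left to right, and credit $i$ at a cutting point if the last $i$-segment of the preceding piece is paid for $k$. In an $(r+1)k$-rich segment, at most $r$ witnesses are cut, so one of the at most $r+1$ parts is $k$-rich. The resulting credit, like an initial credit, is passed on to the end of the segment. ∎

## 5. A Generic Algorithm

A *solver* for an automaton $\mathcal B$ is a procedure deciding, given $p,q$ and a regular language $K$, whether $L^{pq}(\mathcal B)\cap K$ is persistent. Let $W$ be a regular language closed under factors. An automaton is *over $W$* if all its paths are labeled in $W$. A base is *effective over $W$* if:

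- **(F1)** For $n\geq1$ and $|u|\leq1$, the language $\{v\mid u\sqsubseteq^\nu_{n,k}v\}$ is regular, computable and independent of $k$.
- **(F2)** Given an automaton $\mathcal B$ over $W$ with a solver, and $p,q,\nu$, one can compute an automaton recognizing ${\downarrow}^\nu_0L^{pq}(\mathcal B)$ whose tests are regular languages.

**Theorem 5.1.** *For a base effective over $W$, one can decide whether $L_1\cap{\downarrow}^\nu_nL_2$ is persistent, given $n$, $\nu$ and regular languages $L_1,L_2\subseteq W$.*

The algorithm alternates two reductions. The first removes a counter. The second removes an operator $\downarrow$, at the price of new counters whose tests have a lower level.

**Proposition 5.2.** *The pairs $(p,q)$ such that $L^{pq}(\mathcal A)$ is persistent can be computed from the graph and counter data of $\mathcal A$, given the answers to the following questions. For each counter $i$ and all configurations $p',q'$ of $\mathcal A-i$:*

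- *is $L^{p'q'}(\mathcal A-i)$ persistent?*
- *is $L^{p'q'}(\mathcal A-i)\cap A^+\cap X^i$ persistent?*

**Proposition 5.3.** *Assume (F1) and let $n\geq1$. Given an automaton $\mathcal B$ with a solver, and $p,q,\nu$, one can compute an automaton recognizing ${\downarrow}^\nu_nL^{pq}(\mathcal B)$, all of whose tests have the form ${\uparrow}^\rho_{n-1}L^{p'q'}(\mathcal B)$.*

We first derive the theorem, and then prove the propositions.

### 5.1. Proof of Theorem 5.1

By induction, call an automaton *admissible* if it is over $W$ and each of its tests is either regular or of the form ${\uparrow}^\rho_mL^{pq}(\mathcal C)$ with $\mathcal C$ admissible. Such an automaton has a finite description. Its *tree* has one edge at the root for each counter. For a regular test, this edge has label $0$ and leads to a leaf. For a test ${\uparrow}^\rho_mL^{pq}(\mathcal C)$, it has label $m+1$ and leads to the tree of $\mathcal C$.

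Take trim finite automata for $L_1$ and $L_2$. They are admissible and have obvious solvers. By Proposition 5.3 or (F2), followed by a product, it suffices to decide persistence of the languages $L^{pq}(\mathcal A)$ for admissible $\mathcal A$.

We do so by answering the questions of Proposition 5.2 recursively. Fix a counter $i$, and let $\tau_0$ be the tree of $\mathcal A-i$. Taking a product with a finite automaton does not change the tree. So the first question is a recursive call with tree $\tau_0$, and so is the second if $X^i$ is regular.

Suppose now that $X^i={\uparrow}^\rho_mT$, where $T$ is a language of an admissible automaton $\mathcal C$ with tree $\theta$. Write $L^{p'q'}(\mathcal A-i)\cap A^+$ as a language $L$ of an admissible automaton $\mathcal B$ with tree $\tau_0$. By Fact 4.2, we must decide whether $T\cap{\downarrow}^\rho_mL$ is persistent.

Recursive calls with tree $\tau_0$ provide a solver for $\mathcal B$. Hence Proposition 5.3, or (F2) if $m=0$, yields an automaton recognizing ${\downarrow}^\rho_mL$. We make a recursive call on its product with $\mathcal C$, which is admissible. The tree of this product is $\theta$ with finitely many new root edges labeled $m$, each leading to a leaf or to a copy of $\tau_0$.

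Thus each recursive call performs a *move* on a finite tree with edges labeled in $\mathbb N$. A move chooses a root edge, with label $m$ and subtree $\theta$. Let $\tau_0$ be the tree without this edge and its subtree. The move then goes:

- either to $\tau_0$;
- or, if $m\geq1$, to $\theta$ with finitely many new root edges labeled $m-1$, each leading to a leaf or to a copy of $\tau_0$.

It remains to prove the following lemma.

**Lemma 5.4.** *There is no infinite sequence of moves.*

*Proof.* Call a tree *terminating* if no infinite sequence starts from it. We prove the following claim. Let $\tau$ be terminating, and obtain $\tau'$ by attaching, at arbitrary nodes of $\tau$, finitely many edges labeled $m$ that lead to terminating trees. Then $\tau'$ is terminating. The lemma follows by induction on the size of the tree, attaching one root edge at a time.

We use induction first on $m$, then on $\tau$ along moves, and then on the number of attached edges. Consider a move from $\tau'$.

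Suppose that the chosen edge belongs to $\tau$. We can make the corresponding move from $\tau$. The result of the move from $\tau'$ is the result of the move from $\tau$, with finitely many copies of the attached edges. It is terminating by induction on $\tau$.

Suppose that the chosen edge is an attached one, leading to $\theta$. The remaining tree $\tau'_0$ has fewer attached edges, so it is terminating. The other possible results arise from the terminating tree $\theta$ by attaching edges labeled $m-1$ that lead to leaves or to $\tau'_0$. They are terminating by induction on $m$. ∎

### 5.2. Proof of Proposition 5.2

If there is no counter, persistence is reachability. Otherwise, write $p-i$ and $p+i$ for $p$ with the credit for $i$ removed or added. Call a pair $(p,q)$ *basic* in each of the following cases.

1. Some path of length at most one is a $2$-run from $p$ to $q$.
2. For some $i$, the language $L^{p-i,\,q-i}(\mathcal A-i)$ is persistent, and $p$ credits $i$ if $q$ does.
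3. For some $i$, we have $q=p+i$, where $p$ is a configuration of $\mathcal A-i$. Moreover, there is a configuration $p'$ of $\mathcal A-i$ such that the vertices of $p$ and $p'$ are in $V_i$, and both $L^{pp'}(\mathcal A-i)\cap A^+\cap X^i$ and $L^{p'p}(\mathcal A-i)$ are persistent.

Basic pairs are computable from the given answers. We show that $L^{pq}(\mathcal A)$ is persistent if and only if $(p,q)$ is in their transitive closure.

**Correctness.** A basic pair has $k$-runs for all $k$. In case 1, this is because a path of length at most one has no $2$-rich segment. Case 2 is immediate. In case 3, go $k$ times around the cycle through $p$ and $p'$. We conclude by concatenating runs.

**Completeness.** Choose $k_0\geq2$ such that every non-persistent graded language among those in the questions is empty at index $k_0$. Let $s$ exceed the number of configurations, and put $k_1=(2s+1)k_0$.

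Take a $4k_1$-run from $p$ to $q$. Write it as $\alpha_1e_1\cdots\alpha_{m-1}e_{m-1}\alpha_m$, where the $e_l$ are edges, each $\alpha_le_l$ contains a reset of every counter, and each $\alpha_l$ avoids the resets of some counter. This is obtained by repeatedly removing the shortest prefix that resets all counters.

Cut before and after each $e_l$. No segment contains an entire $\alpha_le_l$, so none has more than three cutting points in its interior. By Lemma 4.3, all the pieces become $k_1$-runs. The edges $e_l$ give basic pairs by case 1.

Consider a piece $\alpha_l$, from $p_1$ to $q_1$, without $i$-resets. If it does not fall under case 2, then $q_1$ credits $i$ and $p_1$ does not. Hence it is $k_1$-rich for $i$. View it as a run of $\mathcal A-i$, select $s$ witnesses, and cut at their ends. By Lemma 4.3 we get $k_0$-runs, and two of the witnesses start in the same configuration $p_2$.

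By the choice of $k_0$, the pair $(p_2,p_2+i)$ is basic by case 3. The pairs $(p_1,p_2)$ and $(p_2+i,q_1)$ are basic by case 2. ∎

### 5.3. Proof of Proposition 5.3

Write $L^{pq}$ for $L^{pq}(\mathcal B)$. A *triple* is a tuple $(p,\nu,q)$, where $p,q$ are configurations and $\nu\in N$. Let $S$ be the collection of sets of triples that are closed under increasing the middle component. It is a finite semigroup for the product
$$fg=\{(p,\nu,q')\mid \exists (p,\nu_1,q)\in f,\ \exists(q,\nu_2,q')\in g,\ \nu_1\nu_2\leq\nu\},$$
which distributes over union. Let $\langle t\rangle$ be the least element of $S$ containing the triple $t$. For a word $u$, define two elements of $S$:
$$\gamma_k(u)=\{(p,\nu,q)\mid u\in({\downarrow}^\nu_nL^{pq})_k\},\qquad\xi_k(u)=\{(p,\nu,q)\mid u\in({\uparrow}^{\bar\nu}_{n-1}L^{pq})_k\}.$$
Both decrease with $k$. Lemmas 4.1 and 4.3 give the following properties.

- **(a)** $\gamma_k(u)\subseteq\xi_k(u)$, $\ \gamma_k(u)\gamma_k(u')\subseteq\gamma_k(uu')$ and $\xi_k(u)\xi_k(u')\subseteq\xi_k(uu')$.
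- **(b)** For all $k,r$ there is $k'$ such that $\gamma_{k'}(u_1\cdots u_s)\subseteq\gamma_k(u_1)\cdots\gamma_k(u_s)$ whenever $1\le s\leq r$.
- **(c)** If $y\sim_{n,k}yy$, then $\gamma_k(y)\xi_k(y)\gamma_k(y)\subseteq\gamma_k(y)$.

For $|u|\leq1$, the set $\gamma_\infty(u)=\bigcap_k\gamma_k(u)$ is computable using (F1) and the solver.

**Blocks.** We certify lower bounds on $\gamma_k$ by trees, called *$(c,k)$-blocks*. Each block has a height, spells a nonempty word, and has a *value* in $S$. A block of height $0$ is a letter $a$, with value $\gamma_\infty(a)$.

A block of height $j+1$ is a nonempty sequence of blocks of height $j$, its *children*. It is of one of two kinds. Here and below, a *stretch* is a nonempty sequence of consecutive blocks, and we also use it to denote the word it spells.

- A *product*. Its value is the product of the values of its children.
- A *loop with triple $t$*. All its children have the same idempotent value $e$, and there are $c$ disjoint stretches $z$ of children with $t\in\xi_k(z)$. Its value is $e\cup e\langle t\rangle e$.

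Let $d$ be the number of $\mathcal J$-classes of $S$, and put $h=3d$.

**Lemma 5.5 (Correctness).** *For every $k$ there is $c(k)$ such that, for $c\geq c(k)$, the value of any $(c,k)$-block spelling $u$ is included in $\gamma_k(u)$.*

**Lemma 5.6 (Completeness).** *For all $k$ and $c\geq c(k)$, there is $\ell$ such that every nonempty word $u$ is spelled by a $(c,k)$-block of height $h$ whose value includes $\gamma_\ell(u)$.*

These lemmas imply the proposition. Apart from the condition on the $c$ stretches, blocks of height $h$ can be guessed and checked by a finite automaton. For each height, it stores the kind of the current block and the values needed to check and evaluate it. We require loops to have at least two letters, and we accept if the value at the root contains $(p,\nu,q)$.

Add a counter $i=(j,t)$ for each height $1\le j\leq h$ and each triple $t=(p',\rho,q')$.

- The $i$-resets are the edges reading the first or last letter of a loop of height $j$ with triple $t$. Those reading the last letter are the $i$-checks.
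- The set $V_i$ consists of the vertices at which a block of height $j-1$ has just ended.
- The test is ${\uparrow}^{\bar\rho}_{n-1}L^{p'q'}$, whose $k$-th term is $\{z\mid t\in\xi_k(z)\}$.

An accepting $k$-run yields a $(k,k)$-block. Conversely, a $(k+2,k)$-block with an accepted value yields an accepting $k$-run: in each loop, discard the stretches containing the first or last letter. By the two lemmas, the automaton recognizes ${\downarrow}^\nu_nL^{pq}$ on nonempty words. Finally, we make it accept $\varepsilon$ exactly when $(p,\nu,q)\in\gamma_\infty(\varepsilon)$.

*Proof of Lemma 5.5.* Let $c(k)$ be given by Fact 3.1 for $A^*/{\sim_{n,k}}$ and $m=1$. We use induction on the height. Letters are immediate, and products follow from (a).

In a loop, every stretch $y$ of children satisfies $e\subseteq\gamma_k(y)$. Partition the children into $c$ stretches, each containing one of the given stretches $z$. Some concatenation $y$ of consecutive parts satisfies $y\sim_{n,k}yy$.

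By (a), $\xi_k(y)$ includes $\langle t\rangle$ multiplied on each side by $e$ or by nothing. By (c), we get $e\langle t\rangle e\subseteq\gamma_k(y)$. Multiplying by the remaining children gives $e\langle t\rangle e\subseteq\gamma_k(u)$. ∎

*Proof of Lemma 5.6.* For a stretch $\pi$, let $\beta(\pi)$ be the product of the values of its blocks. Call $\pi$ *$\ell$-exact* if $\gamma_\ell(\pi)\subseteq\beta(\pi)$. By (b), we have:

> $(*)$ For all $r$ and $\ell$ there is $\ell'$ such that any concatenation of at most $r$ stretches that are $\ell$-exact is $\ell'$-exact.

Choose ideals $S=I_0\supset I_1\supset\dots\supset I_d=\emptyset$ such that each $I_j\setminus I_{j+1}$ is one $\mathcal J$-class. We prove the following by induction on $j$. There is $\ell_j$ such that every nonempty word is a concatenation of $\ell_j$-exact blocks of height $3j$, all of which, except possibly the last, have their value in $I_j$. The case $j=d$ is the lemma. For $j=0$, use the letters.

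For the induction step, let $J=I_j\setminus I_{j+1}$ and $\ell=\max(\ell_j,k)$. We find $\ell'\geq\ell$ such that every stretch of $\ell$-exact blocks of height $3j$ with values in $I_j$ satisfies one of the following.

1. It is $\ell'$-exact.
2. Some nonempty prefix of it can be made into an $\ell'$-exact block of height $3j+3$ with value in $I_{j+1}$.

This suffices. Indeed, set aside the last block of the word and apply case 2 as long as possible. Then merge what remains with the last block into a product, using $(*)$. Heights are adjusted by products with a single child.

*Finding the leaks.* Say that a stretch *leaks* if it has the form $b\pi b'$, with $b,b'$ blocks and $\pi$ a stretch, and
$$\beta(b)\,\gamma_\ell(\pi)\,\beta(b')\not\subseteq\beta(b\pi b').$$
By (b), all stretches that do not leak are exact for one common index.

Let $m$ be $c$ times the number of triples, and let $r$ be given by Fact 3.1 for $S$ and $m$. Cut the given stretch into *pieces* by repeatedly removing the shortest leaking prefix. What remains at the end does not leak. Each piece is a non-leaking stretch followed by one block.

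By $(*)$, there is therefore an $\ell'\geq\ell$, independent of the given stretch, with the following properties. If there are fewer than $r$ pieces, case 1 holds. Otherwise, the concatenation $\pi_0$ of the first $r$ pieces is $\ell'$-exact.

If $\beta(\pi_0)\in I_{j+1}$, make $\pi_0$ a product, and case 2 holds. So assume $\beta(\pi_0)\in J$. Then every stretch inside $\pi_0$ has its $\beta$-value in $J$. By the choice of $r$, there are consecutive concatenations of pieces $z_1,\dots,z_m$ in $\pi_0$ with the same idempotent value $e\in J$.

*Using the leaks.* We claim that for each $z=z_l$ there is $t\in\xi_k(z)$ with $e\langle t\rangle e\not\subseteq e$. Write $z=b\pi b'\pi'$, where $b\pi b'$ leaks. If $\pi'$ is empty, let $\beta(\pi')=1\in S^1$. Put
$$g=\beta(b)\,\gamma_\ell(\pi)\,\beta(b')\,\beta(\pi').$$
By Lemma 5.5 and (a), we have $g\subseteq\xi_k(z)$. So it suffices to show that $ege\not\subseteq e$.

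Since $e=e\beta(z)=\beta(z)e$, both $e\beta(b)$ and $\beta(b')\beta(\pi')e$ lie in $J$. Fact 3.2 gives $f,f'\in S^1$ with
$$\beta(b)=fe\beta(b)\qquad\text{and}\qquad\beta(b')=\beta(b')\beta(\pi')ef'.$$
If $ege\subseteq e$, then
$$\beta(b)\gamma_\ell(\pi)\beta(b')=f\,ege\,f'\subseteq fef'=fe\beta(z)ef'=\beta(b\pi b').$$
This contradicts the leak, and the claim follows.

By the choice of $m$, one triple $t$ serves for $c$ of the $z_l$. Make each $z_l$ a product, and make $z_1\cdots z_m$ a loop with triple $t$. Its value $e'=e\cup e\langle t\rangle e$ satisfies $e'=ee'e$ and $e\subsetneq e'$.

If $e'\in J$, then $(e')^s=e$ for some $s\geq1$ by Fact 3.2. This gives $e'=e'e^{s-1}\subseteq(e')^s=e$, which is false. Hence $e'\in I_{j+1}$.

Now make $\pi_0$ a product of this loop and of the other blocks. Its value lies in $I_{j+1}$ and includes $\beta(\pi_0)$, so the new block is $\ell'$-exact. Thus case 2 holds. ∎

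## 6. A Separation Algorithm for Regular Signatures

We prove Item a) of Theorem 2.1. Let $\sigma$ be an ordered regular signature of maximal arity $d$. Encode a word with a tuple of positions over the alphabet $A\times\{0,1\}^d$, using one track per position, and identify $A$ with $A\times\{0\}^d$. Let $\mu$ be a morphism into a finite monoid $M$ that recognizes, for every predicate, the language of correct encodings satisfying it.

**The base.** Let $N$ be the monoid of subsets of $M\times M$, ordered by inclusion. The involution exchanges the two components. Put
$$[a]=\{(\mu(a,c),\mu(a,c))\mid c\in\{0,1\}^d\},\qquad u\sqsubseteq^\nu_{0,k}v\iff(\mu(u),\mu(v))\in\nu.$$
Properties (P1)–(P3) are clear. Let $G\in N$ be the set of pairs whose two components agree on acceptance for every predicate.

This base is effective over $A^*$. For (F1), the case $n=1$ is a condition on $\mu$-values of factors of $v$. For $n\geq2$, the relation forces $v=u$ and is then independent of $k$. For (F2), ${\downarrow}^\nu_0L$ is equivalent to the union of the languages $A^*\cap\mu^{-1}(m)$, over the pairs $(m,m')\in\nu$ such that $L\cap\mu^{-1}(m')$ is persistent.

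By Theorem 5.1 and Fact 3.3, Item a) follows from the next proposition.

**Proposition 6.1.** *If $u\sqsubseteq^G_{n,k}v$, then $u\preccurlyeq_{n,k}v$. Conversely, for all $n,k$ there is $k'$ such that $u\preccurlyeq_{n,k'}v$ implies $u\sqsubseteq^G_{n,k}v$.*

*Proof.* An *alignment* is a pair of markings $u_0a_1\cdots a_ru_r$ and $v_0a_1\cdots a_rv_r$ with the same marked letters. Its *profile* is
$$\{(\mu(u_0),\mu(v_0))\}\,[a_1]\cdots[a_r]\,\{(\mu(u_r),\mu(v_r))\}.$$
This is the set of pairs of $\mu$-values obtained by decorating the marked positions identically in both words. Hence erasing marks can only shrink the profile. Since $\sigma$ contains the order and the letters, the partial isomorphisms are exactly the alignments whose profile is included in $G$.

Say that Duplicator *achieves $\nu$* in a game if she can ensure that the pebbles form an alignment with profile included in $\nu$. We prove both statements for arbitrary $\nu$ in place of $G$, by induction on $n$. The case $n=0$ is the definition.

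For the first statement, Duplicator plays an answer to Spoiler's marking. She then plays independently in each pair of factors.

For the second, let $k''$ be the bound for $n-1$ and $k$, and put $k'=(k+1)|N|k''$. Suppose that Duplicator achieves $\nu$ in the $(n,k')$-game. Given a marking of $u$ with at most $k$ marks, her strategy provides a marking of $v$. We continue the play as follows.

For each pair of factors $(v_i,u_i)$ and each $\rho\in N$, consider the $(n-1,k'')$-game on this pair. If Duplicator does not achieve $\bar\rho$ in it, Spoiler has a strategy preventing this. Let him play all these strategies simultaneously, which takes at most $k'$ pebbles per round. Duplicator preserves the order, so her replies stay in the corresponding factors.

Let $\nu_i$ be the final profile on $(u_i,v_i)$. Then $\nu_0[a_1]\cdots[a_r]\nu_r\subseteq\nu$. Spoiler cannot have played a strategy preventing $\bar\nu_i$ on $(v_i,u_i)$, since the pebbles belonging to it would have a profile included in $\bar\nu_i$. Hence Duplicator achieves $\bar\nu_i$ there, and induction gives $v_i\sqsubseteq^{\bar\nu_i}_{n-1,k}u_i$. ∎

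## 7. Separation Algorithms for Traces

### 7.1. Normal Forms

Fix a linear order on $A$. Let $W$ be the set of *normal forms*, the words that are lexicographically least in their class. By [1], a word is in $W$ if and only if it has no factor $bwa$ with $a<b$ and $a$ independent of all letters of $bw$. Thus $W$ is regular and closed under factors.

Let $\lhd$ be either $E$ or $\prec$. In both cases, $\prec$ is $\Sigma_1[\lhd]$-definable, since a shortest $E$-path uses each letter at most twice. On positions carrying the same letter, $\lhd$ is the word order.

A language is *$\Sigma_n[\lhd]$-definable on $W$* if it agrees on $W$ with the language of such a sentence. Every trace has a normal form. Hence a sentence over $\lhd$ separates two trace languages as soon as it separates their normal forms.

The order of the normal form is known to be FO-definable [8]. We need a bound on alternation that does not depend on the alphabet.

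**Lemma 7.1.** *On words of $W$, the order $<$ is defined by a $\Sigma_2[\lhd]$ formula.*

*Proof.* Let $\lambda(x)$ be the letter at $x$. Let $\mathrm{last}_c(y)$ be the last position $z\preceq y$ carrying $c$, if there is one. We claim that $x<y$ holds if and only if
$$x\prec y,\quad\text{or, for some letter }c>\lambda(x),\quad \mathrm{last}_c(y)\text{ exists and }\neg(\mathrm{last}_c(y)<x).$$
The right side clearly implies $x<y$. Conversely, suppose that $x<y$ and $x\not\prec y$. Let $z$ be the first position after $x$ with $z\preceq y$. Then $\lambda(z)$ is independent of all letters from $x$ up to, but excluding, $z$. As the word is in $W$, we get $c=\lambda(z)>\lambda(x)$. Moreover, $x<z\leq\mathrm{last}_c(y)$.

In this recursion, the letter of the first argument increases strictly. Unfolding it gives a Boolean combination of conditions on letters, on $\prec$ and on existence, applied to finitely many terms built from the functions $\mathrm{last}_c$. The graph and the domain of each function are Boolean combinations of $\Sigma_1[\lhd]$ formulas. Quantifying existentially over the values of the terms yields a $\Sigma_2[\lhd]$ formula. ∎

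**Lemma 7.2.** *Let $n\geq2$. If $K_0,\dots,K_r$ are $\Sigma_n[\lhd]$-definable on $W$, then so is $K_0a_1K_1\cdots a_rK_r$.*

*Proof.* Guess the marked positions $x_1<\dots<x_r$. For each $i$ and each letter $c$, guess the last $c$-position before $x_i$ and the first one after $x_i$, or that they do not exist. These guesses are checked by Lemma 7.1 and by $\Pi_1$ formulas stating that no other $c$-position intervenes.

With these parameters, membership of a position in each factor is quantifier-free. Each factor is in $W$, and its relation $\lhd$ is the restriction of the relation of the whole word. It remains to relativize the sentences defining the $K_i$ to the factors. ∎

### 7.2. Dependence Graphs

We prove Item c). As $E$ is quantifier-free definable from $<$, a separator over $E$ gives one over $<$ at the same level.

For the converse, we use the classical description of the word hierarchy [21, 14, 2, 15]. Languages of $\Sigma_2[<]$ are finite unions of products $B_0^*a_1\cdots a_rB_r^*$ with $B_i\subseteq A$. Languages of $\Sigma_{n+1}[<]$ are finite unions of products $K_0a_1\cdots a_rK_r$ with $K_i\in\mathcal B\Sigma_n[<]$.

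Each $B^*$ is $\Pi_1[E]$-definable. By Lemma 7.2 and induction, every $\Sigma_n[<]$ language with $n\geq2$ is therefore $\Sigma_n[E]$-definable on $W$. The same follows for Boolean combinations. This proves Item c) for $n\geq2$.

Let $n=1$, and suppose that $L_1$ is $\Sigma_1[<]$-separable from $L_2$. Then no word of $L_1$ is a scattered subword of a word of $L_2$. By Higman's lemma, $L_1$ has finitely many subword-minimal words. Take the $\Sigma_1[E]$ sentence stating that the dependence graph of one of them embeds. It holds on $L_1$. Each of its models has a subword in $L_1$, since $L_1$ is closed under equivalence. Hence it is a separator. ∎

### 7.3. The Causal Order

We turn to Item b). Here we cannot simply add $<$ to the signature, since the last block of quantifiers could then observe the order of concurrent events. Instead, we put that block into the base, using the following fact.

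**Fact 7.3.** *Let $Y$ be a set of positions of $v$. Every linear order on $Y$ extending $\prec$ is induced by some word equivalent to $v$.*

Indeed, the union of this order with $\prec$ is acyclic, and the linear extensions of $\prec$ give the words equivalent to $v$.

**The first level.** The relation $\prec$ is a regular predicate. We claim that $\Sigma_1[\prec]$-separability coincides with $\Sigma_1[<,\prec]$-separability, which is decidable by Item a).

Write a $\Sigma_1[<,\prec]$ separator as a finite disjunction of sentences, each asserting that a given substructure of some word occurs. Forget $<$ in these substructures. The new sentence still holds on $L_1$. If it held on $v\in L_2$, then by Fact 7.3 the old one would hold on a word equivalent to $v$, which also belongs to $L_2$. This proves the claim.

**The base.** For the higher levels, let $N$ be trivial and omit $\nu$. The *anchors* of a word are the first and last occurrences of its letters. Let $u\sqsubseteq_{0,k}v$ if $u$ and $v$ contain the same letters and the following holds. For every set $Y$ of at most $k$ positions of $u$, the set $Y$ together with the anchors embeds into $v$ as a labeled causal order, each anchor going to the corresponding anchor.

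In a product $uu'$, a position $x$ of $u$ causally precedes a position $y$ of $u'$ exactly when there are dependent letters $a,b$ such that $x\preceq{}$ the last $a$ of $u$, and the first $b$ of $u'$ ${}\preceq y$. Hence such embeddings can be glued along products, which gives (P2).

Property (P1) is clear. The relation $\sqsubseteq_{0,k}$ is a preorder whose associated equivalence has finite index, which gives (P3). By induction, every $\sqsubseteq_{m,k}$ is a preorder.

For $n\geq2$, Item b) follows from Theorem 5.1 and the next two propositions.

**Proposition 7.4.** *Let $n\geq2$. A recognizable trace language $L_1$ is not $\Sigma_n[\prec]$-separable from another one $L_2$ if and only if $(L_1\cap W)\cap{\downarrow}_{n-1}(L_2\cap W)$ is persistent.*

**Proposition 7.5.** *This base is effective over $W$.*

*Proof of Proposition 7.4.* If $u\sqsubseteq_{n-1,k}v$, then Duplicator wins the $(n,k)$-game for $\prec$. For $n-1$ rounds, she plays answers to markings. In the last round, she glues the embeddings provided by the base. Thus persistence excludes a separator.

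For the converse, fix $k$. We show by induction on $m$ that, for every $u$, the following hold on $W$:

1. $\{v\mid v\sqsubseteq_{m,k}u\}$ is $\Sigma_{m+2}[\prec]$-definable;
2. $\{v\mid u\sqsubseteq_{m+1,k}v\}$ is $\Sigma_{m+2}[\prec]$-definable.

For statement 1 with $m=0$, guess the anchors. Then check universally the guess, the alphabet, and the isomorphism types of all $k$-tuples together with the anchors.

Statement 2 follows from statement 1 by Lemma 7.2. Indeed, the set in question is a finite intersection, over the markings of $u$, of marked products of sets as in statement 1.

Finally, the complement of $\{v\mid v\sqsubseteq_{m+1,k}u\}$ is upward closed. By (P3), it is a finite union of sets as in statement 2. This yields statement 1 for $m+1$.

Suppose now that the graded language of the proposition is empty at index $k$. The upward closure of $L_1\cap W$ under $\sqsubseteq_{n-1,k}$ is then disjoint from $L_2\cap W$. It is $\Sigma_n[\prec]$-definable on $W$ by statement 2, so we obtain a separator. ∎

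*Proof of Proposition 7.5.* The language in (F1) is $\{u\}$. For (F2), let $L=L^{pq}(\mathcal B)$, with $\mathcal B$ over $W$. We first describe the finite substructures of $L$ by a regular language. We then close this language under commutation and apply Section 6.

*Patterns.* Let $\hat A=A\cup\{\hat a\mid a\in A\}$, where $\hat a$ has the same dependencies as $a$. A word over $\hat A$ represents a word over $A$ in which the positions without a hat are *selected*.

Let $\sigma$ be the ordered regular signature over $\hat A$ that has, besides $<$ and the letters:

- the causal order $\prec$;
- for each $a\in A$, unary predicates for the first and the last occurrence of $a$ in the underlying word;
- for each $a\in A$, a nullary predicate stating that $a$ occurs in the underlying word.

The *pattern* of a word over $\hat A$ is the substructure on its selected positions, with $<$ forgotten. Equivalent words have isomorphic patterns.

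Choose a morphism $\mu$ from $A^*$ into a finite monoid that recognizes $W$, and such that the pattern of $\hat v_0a_1\hat v_1\cdots a_r\hat v_r$ depends only on the $a_i$ and the $\mu(v_i)$. This is possible because the predicates are regular.

Let $R$ be the set of words $\hat v_0a_1\hat v_1\cdots a_r\hat v_r$ for which there are configurations $p=p_0,q_0,\dots,p_r,q_r=q$ such that:

- each $L^{p_iq_i}(\mathcal B)\cap\mu^{-1}(\mu(v_i))$ is persistent;
- each $a_i$ labels a $2$-run from $q_{i-1}$ to $p_i$.

The language $R$ is regular, and it is computable using the solver. The two parts of Lemma 4.3 give, respectively:

- **(R1)** For every $k$, the pattern of any word of $R$ is obtained by selecting positions in a word of $L_k$.
- **(R2)** For every $r$ there is $k$ such that selecting at most $r$ positions in a word of $L_k$ always gives the pattern of a word of $R$.

The word given by (R1) can be chosen with the same $\mu$-value as the underlying word, so all underlying words of $R$ are in $W$. Order $\hat A$ by placing $\hat a$ immediately after $a$. Then $R$ consists of normal forms over $\hat A$.

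Its closure $R'$ under equivalence is therefore regular and computable. This is due to Ochmański [13]. It also follows by substituting the formula of Lemma 7.1 for $<$ in an MSO definition of $R$.

*Reduction to $\sigma$.* Let $H_k$ be the set of words $u\in A^*$ such that $u\preccurlyeq_{1,k}v'$ for some $v'\in R'$, in the signature $\sigma$. We claim that $H$ is equivalent to ${\downarrow}_0L$.

Fix $k$. In any word $u\in A^*$, choose a set $Y$ of positions containing the anchors. Require also that $Y$ contain, for every tuple of at most $k$ positions, a tuple of the same $\sigma$-isomorphism type over the anchors. The size of $Y$ can be bounded by some $r\geq k$ independent of $u$.

Suppose that $u\in({\downarrow}_0L)_{k'}$, with $k'$ large. The pattern of $Y$ is then obtained by selecting positions in a word of $L_{k'}$. By (R2), it is the pattern of a word of $R$. By Fact 7.3, some equivalent word $v'\in R'$ has its selected positions in the same order as in $u$. By the choice of $Y$, we get $u\preccurlyeq_{1,k}v'$, so $u\in H_k$.

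Conversely, suppose that $u\in H_r$. Then $Y$ embeds into the pattern of a word of $R$. By (R1), it embeds into some $v\in L_k$ containing the same letters as $u$, with anchors going to anchors. By the choice of $Y$, we get $u\sqsubseteq_{0,k}v$. This proves the claim.

By Proposition 6.1, $H$ is equivalent to $A^*\cap{\downarrow}^G_1R'$, computed in the base of Section 6 for $\sigma$. Apply Proposition 5.3 in that base to a finite automaton for $R'$, and keep only the edges labeled in $A$. The resulting automaton recognizes $H$. Its tests have the form ${\uparrow}^\rho_0K$ with $K$ regular, and in that base such tests are computable regular languages. This proves (F2), and completes the proof of Theorem 2.1. ∎

## 8. Conclusion

We have shown that separation and membership are decidable at every level $\Sigma_n$ over finite traces, for both the dependence graph and the causal order, and over finite words with any ordered regular signature. In all these settings, the number of quantifier blocks needed to express a first-order property is computable.

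For dependence graphs, Item c) also transfers to traces every decidability result on $\mathcal B\Sigma_n[<]$ with $n\geq2$. We do not treat the Boolean levels for the causal order or for general signatures. Our termination argument relies on tests being well founded, and the natural tests for these levels refer to themselves. We also leave open the case of infinite traces, and the complexity of the problems.
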